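\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathcal T}}
\def\conv{\operatorname{conv}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Unbounded dilation factors]{Unbounded dilation factors for regular
unimodular triangulations via tropical slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Knudsen, Mumford and Waterman, every lattice
polytope~$P$ has a dilate $cP$ with a regular unimodular triangulation.
Thus every normal semigroup ring coming from a polytope has a Veronese
subring that degenerates to a Cohen--Macaulay Stanley--Reisner ring.  We
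prove that $c$ cannot be bounded in terms of $d = \dim P$, for any
$d \geq 3$.  Almost all empty lattice tetrahedra of volume~$q$ require
$c \geq (1-o(1)) \log_{3/2}\log q$, although their fourth dilates always
have unimodular triangulations.  The proof cuts a regular triangulation
into a sequence of plane tropical curves and carries a Lipschitz path from
each curve to the next.  It also shows that Gorenstein terminal toric
fourfold singularities do not have projective toric resolutions with
uniformly bounded discrepancies.
\vskip 1ex
\noindent
{\it 2020 MSC:} 52B20, 13F65 (primary); 13P10, 14M25, 14T15 (secondary)
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $P \subset \RR^d$ be a lattice polytope, and let $Q$ be the normal
semigroup of lattice points in the cone over~$P$.  Polyhedral geometry
decides which quotients of $k[Q]$ by radical monomial ideals are
Cohen--Macaulay \cite{Mil}, and this theory is most explicit for
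Stanley--Reisner rings, where the semigroup is~$\NN^n$ \cite{ER}.  The
usual way to pass from $Q$ to $\NN^n$ is Gr\"obner degeneration.  When
$k[Q]$ is generated in degree one, its toric ideal has a squarefree
initial ideal precisely when $P$ has a regular unimodular triangulation
\cite[Chapter~8]{Stu96}.  Such triangulations need not exist \cite{OH}, but
Knudsen, Mumford and Waterman proved that some dilate $cP$ has one
\cite[Chapter~III]{KKMS}.  Write $\kappa(P)$ for the least such $c \geq 1$.

It is a long-standing question whether the dilation factor can be chosen
to depend only on~$d$; see \cite[Problem~2.13]{Stu97} and \cite{HPPS}.  The
question has two forms, according to whether regularity is required.
Several weaker properties do appear at a uniform rate: $cP$ is normal for
$c \geq d-1$, Koszul for $c \geq d$ \cite{BGT}, and covered by unimodular
simplices once $c$ exceeds a constant depending on~$d$ \cite{BG}.  For
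$d=3$, Kantor and Sarkaria \cite{KS} showed that $4P$ has a unimodular
triangulation, and Santos and Ziegler \cite{SZ} extended this to all
$c \geq 6$.  These triangulations do not come with a proof of regularity.
In general dimension, \cite{HPPS} gives a doubly exponential bound
on~$\kappa(P)$ that involves the volume, and Liu \cite{Liu} shows that all
sufficiently large dilates of a fixed~$P$ have unimodular triangulations.

We settle the regular form of the question, which is the form relevant to
Gr\"obner degenerations and projective morphisms.  To our knowledge it was
open for every $d \geq 3$.  There are three things to do:
\begin{itemize}
\item
Encode a regular triangulation of a dilated empty tetrahedron by its
\textbf{tropical slices}.
\item
Show that a \textbf{passage} through one slice produces a passage through
the next.
\item
Conclude that \emph{$\kappa$ is unbounded on lattice $d$-polytopes for
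every $d \geq 3$}.
\end{itemize}

The main result, Theorem~\ref{t:main}, is quantitative.  For a typical
empty tetrahedron $T$ of volume~$q$ and a fixed~$c$, every regular
triangulation of~$cT$ has a simplex whose volume is at least a positive
power of~$q$.  Corollary~\ref{c:kappa} deduces the unboundedness
of~$\kappa$.  Corollaries~\ref{c:veronese} and~\ref{c:res} give the
consequences for Veronese subrings and for toric resolutions.

The argument runs as follows.  An empty tetrahedron is the convex hull of
two skew segments in adjacent lattice planes \cite{Whi}, so $cT$ has $c+1$
horizontal layers.  Studying $cT$ layer by layer goes back to
\cite{KS,SZ}.  A regular triangulation determines a tropical curve for
each layer.  The top curve consists of horizontal lines and the bottom
curve of vertical lines.  If all simplices are small, then edges of
consecutive curves can meet only when their slopes are comparable
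(Lemma~\ref{l:meet}).  We travel from left to right along a path of
controlled slope that avoids all steep edges.  This is trivial for the top
curve and impossible for the bottom one.  Proposition~\ref{p:step} moves
such a path down one layer at a controlled cost, so there must be many
layers.

The form of the question that allows nonregular triangulations is not
settled here for $d \geq 4$; see Section~\ref{sec:further}.

\subsection*{Notational conventions}
Triangulations of lattice polytopes have lattice points as vertices, but
need not use all of them.  A triangulation is \textbf{regular} if its
maximal simplices are the maximal domains of linearity of a convex
function.  The \textbf{volume} of a lattice simplex is normalized so that
unimodular simplices have volume~$1$.  The \textbf{slope} of a line or
segment in the plane means the absolute value of its usual slope, an
element of $[0,\infty]$.  Piecewise linear functions are continuous and
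have finitely many pieces.  We write $\|\alpha\|$ for the distance from
$\alpha$ to the nearest integer, and $k$ is any field.

\section{Tropical slices}\label{sec:slices}

This section attaches a sequence of plane curves to a regular
triangulation, and records how the lattice constrains their edges.

\begin{defn}\label{d:T}
For coprime integers $0<p<q$, set
\begin{align*}
  T(p,q) &= \conv\{(0,0,0),\ (1,0,0),\ (0,0,1),\ (p,q,1)\} \subset \RR^3,\\
  \delta(p,q) &= \min_{0<n<q}\ n\,\|np/q\|.
\end{align*}
\end{defn}

The tetrahedron $T=T(p,q)$ has volume~$q$ and is \textbf{empty}, meaning
that its vertices are its only lattice points.  By \cite{Whi}, every empty
tetrahedron of volume $q>1$ has this form.  The number
$\delta=\delta(p,q)$ lies in $(0,1/2]$.  It is a normalization of
Zaremba's figure of merit from numerical integration
\cite[Chapter~5]{Nie}.

Apply the linear map $(m,n,t) \mapsto (m-np/q,\ n/q,\ t)$, whose
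determinant is $1/q$.  It takes $\ZZ^3$ to $\Lambda \times \ZZ$, where
$$
  \Lambda = \{(m-np/q,\ n/q) \mid m,n \in \ZZ\}.
$$
It takes the slice of $cT$ at height $t \in [0,c]$ to the rectangle
$$
  R_t = [0,\,c-t] \times [0,\,t].
$$
We use these coordinates until the end of Section~\ref{sec:passages}.

\begin{lemma}\label{l:lattice}
Let $u=(u_1,u_2) \in \Lambda$.  If $u_1u_2=0$, then $u \in \ZZ^2$.
Otherwise $|u_1u_2| \geq \delta/q$.
\end{lemma}
\begin{proof}
Write $u=(m-np/q,\ n/q)$.  If $q$ divides~$n$, then $u \in \ZZ^2$ and both
claims are clear.  If not, let $n_0$ be the remainder of $|n|$ modulo~$q$.
Then $q|u_1u_2| \geq n_0\|n_0p/q\| \geq \delta > 0$.
\end{proof}

Fix an integer $c \geq 1$ and a regular triangulation $\TT$ of~$cT$, given
by a convex function~$w$.  Let $V$ be the largest volume of a tetrahedron
in~$\TT$, and put
\begin{equation}\label{eq:const}
  \eps = \delta/c^4, \qquad K = 36\,V^2/\eps^2.
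\end{equation}

\begin{defn}\label{d:slice}
For $z \in \{0,\dots,c\}$ and $y \in \RR^2$, let
$$
  \psi_z(y) = \max_{x \in R_z}\ \bigl(\<x,y\> - w(x,z)\bigr),
$$
and let $F_z(y) \subseteq R_z$ be the set of maximizers.  The
\textbf{tropical slice} $\Gamma_z$ is the set of $y$ for which $F_z(y)$ is
not a single point.
\end{defn}

We recall the standard duality between regular subdivisions and tropical
curves \cite[Section~3.1]{MS}.  The function $\psi_z$ is convex and
piecewise linear, with subdifferential $F_z(y)$ at~$y$.  Its corner locus
$\Gamma_z$ is a finite union of \textbf{edges}, which we take to be closed
segments, rays or lines.  The closures of the components of
$\RR^2 \smallsetminus \Gamma_z$ are convex polygons, possibly unbounded,
called \textbf{regions}.

On the relative interior of an edge~$e$, the set $F_z(y)$ is a fixed
segment perpendicular to~$e$.  This segment lies in $F_z(y)$ for every
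$y \in e$.  The difference $\xi=(\xi_1,\xi_2)$ of its endpoints, defined
up to sign, is the \textbf{vector} of~$e$.  So the slope of~$e$ is
$|\xi_1/\xi_2|$.

Unbounded edges are dual to segments in the boundary of~$R_z$, so they are
horizontal or vertical.  If $z \geq 1$, then $\Gamma_z$ contains
horizontal rays going to the left and to the right.  Finally, $\Gamma_0$
is a nonempty union of vertical lines, and $\Gamma_c$ is a nonempty union
of horizontal lines.

\begin{lemma}\label{l:face}
For $0 \leq z<c$ and $y \in \RR^2$, there is a simplex $\tau \in \TT$
whose slices at heights $z$ and $z+1$ are $F_z(y)$ and $F_{z+1}(y)$.
\end{lemma}
\begin{proof}
Let $\varphi(x,t)=\<x,y\>-w(x,t)$, and let
$g(t)=\max_{x \in R_t}\varphi(x,t)$ for real $t \in [0,c]$.  The hypograph
of~$g$ is a projection of the hypograph of~$\varphi$, whose vertices lie
over the vertices of~$\TT$.  Hence $g$ is concave and piecewise linear,
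with breakpoints only at integers.  Choose $s$ so that $g(t)+st$ is
constant on $[z,z+1]$.  By concavity, this constant is the maximum of
$\varphi(x,t)+st$ on~$cT$.  The set where that maximum is attained is the
required simplex.
\end{proof}

\begin{lemma}\label{l:size}
Let $e$ be an edge of\/ $\Gamma_z$ with vector~$\xi$, and let $M \geq 1$.
\begin{enumerate}
\item
If $e$ has slope greater than $M$, and $M \leq q$, then
$|\xi_1| \geq \sqrt{\eps M/q}$.
\item
If $e$ has slope at most $M$, then $|\xi_2| \geq \sqrt{\eps/(qM)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:face}, each endpoint of the segment dual to~$e$ is either
a vertex of~$\TT$ or a point where an edge of~$\TT$ crosses height~$z$.
It therefore lies in $\frac1h\Lambda$ for some integer $1 \leq h \leq c$.
Thus $j\xi \in \Lambda$ for some integer $1 \leq j \leq c^2$.

Now use Lemma~\ref{l:lattice}.  If $\xi_1\xi_2=0$, then the nonzero
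coordinate of~$\xi$ has absolute value at least $c^{-2} \geq \sqrt\eps$,
which gives both claims.  Otherwise $|\xi_1\xi_2| \geq \eps/q$.
Multiplying this by $|\xi_1/\xi_2|$ gives~(1), and multiplying it by
$|\xi_2/\xi_1|$ gives~(2).
\end{proof}

The next lemma is the only place where the volumes of the tetrahedra
enter.

\begin{lemma}\label{l:meet}
Let $0 \leq z<c$, $M \geq 1$ and $KM<M' \leq q$.  Then no edge of\/
$\Gamma_z$ of slope greater than $M'$ meets an edge of\/ $\Gamma_{z+1}$ of
slope at most~$9M$.
\end{lemma}
\begin{proof}
Suppose two such edges meet at~$y$, and let their vectors be $\xi$
and~$\xi'$, respectively.  By Lemma~\ref{l:face}, a single tetrahedron
$\sigma \in \TT$ contains $F_z(y)\times\{z\}$ and
$F_{z+1}(y)\times\{z+1\}$.  So $\sigma-\sigma$ contains $(\xi,0)$,
$(\xi',0)$ and a vector of height~$1$.  Now $\sigma-\sigma$ is the convex
hull of the edge vectors of~$\sigma$, and any three of those have
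determinant at most $V/q$ in absolute value.  By multilinearity,
$|\det(\xi,\xi')| \leq V/q$.

On the other hand, $|\xi_2\xi_1'| \leq (9M/M')\,|\xi_1\xi_2'|$, and
$9M/M' \leq 1/2$ because $K \geq 36$.  Lemma~\ref{l:size} then gives
$$
  |\det(\xi,\xi')|\ \geq\ \frac12\,|\xi_1\xi_2'|
  \ \geq\ \frac12\sqrt{\frac{\eps M'}{q}}\sqrt{\frac{\eps}{9qM}}
  \ >\ \frac{\eps\sqrt K}{6q}\ =\ \frac Vq,
$$
a contradiction.
\end{proof}

We also need to know that steep edges are scarce.

\begin{lemma}\label{l:scarce}
Let $1 \leq M' \leq q$, and consider a horizontal band of height~$\eta$.
The parts inside the band of the edges of\/ $\Gamma_z$ with slope greater
than $M'$ have total height at most $c\,\eta\sqrt{q/(\eps M')}$.
\end{lemma}
\begin{proof}
Along a generic horizontal line, $\partial\psi_z/\partial y_1$ is
nondecreasing and takes values in $[0,c]$.  It jumps by $|\xi_1|$ on
crossing an edge with vector~$\xi$.  By Lemma~\ref{l:size}, the line
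crosses at most $c\sqrt{q/(\eps M')}$ edges of slope greater than~$M'$.
Integrate this bound over the horizontal lines in the band.
\end{proof}

\section{Passages}\label{sec:passages}

This section introduces the paths that are carried from each tropical
slice to the one below it.

\begin{defn}\label{d:passage}
An \textbf{$M$-passage} through $\Gamma_z$ is the graph of a piecewise
linear function $\RR \to \RR$ that has all slopes at most~$M$ and meets no
edge of~$\Gamma_z$ of slope greater than~$M$.
\end{defn}

By Lemma~\ref{l:meet}, a passage through $\Gamma_{z+1}$ can meet very steep
edges of~$\Gamma_z$ only in the interiors of regions of~$\Gamma_{z+1}$.  We
will reroute it along the boundaries of these regions.  The difficult case
arises when it enters a region from below and leaves from above, or the
reverse.  Convexity then provides a long stretch on which both the floor
and the ceiling have small slope.

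\begin{lemma}\label{l:channel}
Let $C$ be a closed convex polygon, possibly unbounded.  Let $A=(a,A_2)$
and $B=(b,B_2)$ be boundary points with $\ell=b-a>0$ and
$|B_2-A_2| \leq M\ell$.  Assume that every side of~$C$ containing $A$
or~$B$ has slope at most~$M$.  Then, after possibly reflecting in a
horizontal line, one of the following holds.
\begin{enumerate}
\item
An arc of $\partial C$ from $A$ to~$B$ is a graph over $[a,b]$ with all
slopes at most~$M$.
\item
The part of~$C$ over $[a,b]$ lies in a horizontal band of height
$3M\ell$.  Its lower boundary $g_-$ passes through~$A$ and has slopes at
most $9M$ on $[a,\,a+\frac23\ell]$.  Its upper boundary $g_+$ passes
through~$B$ and has slopes at most $9M$ on $[a+\frac13\ell,\,b]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $[a,b]$, the polygon is the set between a convex function $g_-$ and a
concave function~$g_+$, each either finite or identically infinite.  Since
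$A$ and $B$ lie on no vertical side, each lies on the graph of $g_-$
or~$g_+$.  If they lie on the same graph, then the derivative of that
function is monotone and lies in $[-M,M]$ at both ends.  This gives~(1).

Otherwise we may assume that $g_-(a)=A_2$ and $g_+(b)=B_2$.  Convexity
of~$g_-$ and the hypothesis at~$A$ give $g_-' \geq -M$ on $(a,b)$.
Concavity of~$g_+$ and the hypothesis at~$B$ give $g_+' \geq -M$ on
$(a,b)$.  Therefore
$$
  A_2-M\ell\ \leq\ g_-\ \leq\ g_+\ \leq\ B_2+M\ell\ \leq\ A_2+2M\ell
  \qquad\hbox{on } [a,b].
$$
For $t \leq a+\frac23\ell$, convexity now yields
$$
  g_-'(t)\ \leq\ \frac{g_-(b)-g_-(t)}{b-t}
  \ \leq\ \frac{3M\ell}{\ell/3}\ =\ 9M.
$$
Likewise $g_+'(t) \leq (g_+(t)-g_+(a))/(t-a) \leq 9M$ for
$t \geq a+\frac13\ell$.
\end{proof}

\begin{prop}\label{p:step}
Let $0 \leq z<c$ and $M \geq 1$.  Put $M'=K\,q^{1/3}M^{2/3}$, and assume
that $M<M' \leq q$.  If\/ $\Gamma_{z+1}$ has an $M$-passage, then
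$\Gamma_z$ has an $M'$-passage.
\end{prop}
\begin{proof}
Since $M<q$, we have $M'>KM \geq 36M$.  Let $S$ be the union of the edges
of~$\Gamma_z$ of slope greater than~$M'$.  By Lemma~\ref{l:meet},
\begin{equation}\label{eq:safe}
  \hbox{$S$ is disjoint from every edge of $\Gamma_{z+1}$ of slope at most
  $9M$.}
\end{equation}

Let $\gamma$ be an $M$-passage through~$\Gamma_{z+1}$.  Outside a wide
vertical strip, $\Gamma_{z+1}$ consists of horizontal rays, with at least
one on each side.  After changing $\gamma$ outside that strip, we may
assume that both ends of~$\gamma$ run along such rays.  Then
$\gamma \smallsetminus \Gamma_{z+1}$ is a finite union of bounded open
arcs.  The points of $\gamma \cap \Gamma_{z+1}$ avoid~$S$
by~(\ref{eq:safe}).  So it suffices to replace each of the arcs by a
piecewise linear graph that has the same endpoints, has slopes at
most~$M'$, and avoids~$S$.

Each arc lies in a region $C$ of~$\Gamma_{z+1}$.  Its endpoints $A$
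and~$B$ satisfy the hypotheses of Lemma~\ref{l:channel}, because $\gamma$
is an $M$-passage.  In case~(1) of that lemma, use the boundary arc, which
avoids~$S$ by~(\ref{eq:safe}).

Suppose we are in case~(2).  The reflection affects neither
(\ref{eq:safe}) nor the conclusion of Lemma~\ref{l:scarce}.  Write the band
as $\{m \leq y_2 \leq m+\eta\}$, where $\eta=3M\ell$.  For $s$ in the
interval $J=[a+\frac13\ell,\ a+\frac12\ell]$, let $L_s$ be the segment from
$(s,m)$ to $(s+\eta/M',\,m+\eta)$.  It has slope~$M'$, and it lies over the
middle third of $[a,b]$ because $\eta/M' \leq \ell/6$.

We claim that some $L_s$ avoids~$S$.  A point $y$ of the band lies
on~$L_s$ exactly when $s=y_1-(y_2-m)/M'$.  Along a segment of slope greater
than~$M'$ and height~$h$, this expression varies by at most $2h/M'$.  By
Lemma~\ref{l:scarce}, the set of $s$ for which $L_s$ meets~$S$ thus has
measure at most
$$
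  \frac{2}{M'}\cdot 3cM\ell\sqrt{\frac{q}{\eps M'}}
  \ =\ 6c\ell\,\sqrt{\frac{qM^2}{\eps M'^3}}
  \ =\ \frac{6c\ell}{\sqrt{\eps K^3}}.
$$
By~(\ref{eq:const}), $\eps K^3 \geq 36^3/\eps^5 > 36^2c^2$.  So this
measure is less than $\ell/6$, the length of~$J$, and the claim follows.

Such a segment $L_s$ rises across the whole band, so it meets the graph
of~$g_-$ and then the graph of~$g_+$.  Start at~$A$, follow $g_-$ until it
meets~$L_s$, follow $L_s$ until it meets~$g_+$, and follow $g_+$ to~$B$.
The first and last parts of this graph run along edges of~$\Gamma_{z+1}$ of
slope at most~$9M$, so they avoid~$S$ by~(\ref{eq:safe}).  The middle part
has slope~$M'$ and avoids~$S$ by the choice of~$s$.
\end{proof}

\section{Unboundedness of dilation factors}\label{sec:main}

Iterating Proposition~\ref{p:step} from the top of~$cT$ to the bottom gives
the main theorem.

\begin{thm}\label{t:main}
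Let $0<p<q$ be coprime integers, and let $c \geq 1$ be an integer.  Every
regular triangulation of\/ $cT(p,q)$ contains a tetrahedron of volume
greater than
$$
  \frac{\delta(p,q)}{6c^4}\ q^{\frac16(2/3)^c}.
$$
\end{thm}
\begin{proof}
Keep the notation of Section~\ref{sec:slices}, and set
$$
  M_j=(K^3q)^{1-(2/3)^j} \qquad (j=0,\dots,c).
$$
This sequence is strictly increasing, with $M_0=1$ and
$M_{j+1}=Kq^{1/3}M_j^{2/3}$.  All edges of~$\Gamma_c$ are horizontal, so
any horizontal line is an $M_0$-passage through~$\Gamma_c$.

Suppose that $M_c \leq q$.  By Proposition~\ref{p:step} and induction,
$\Gamma_{c-j}$ has an $M_j$-passage for every $j \leq c$.  For $j=c$ this
is absurd, since $\Gamma_0$ contains a vertical line and every graph meets
that line.  Hence $M_c>q$, which implies $K^3>q^{(2/3)^c}$.  As
$K^3=(6Vc^4/\delta)^6$, this is the stated bound on~$V$.
\end{proof}

The bound is useful when $\delta(p,q)$ is not too small, and that is the
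typical situation.

\begin{lemma}\label{l:generic}
Among the integers $0<p<q$ prime to~$q$, the proportion with
$\delta(p,q)<(\log q)^{-3}$ is $O(1/\log q)$.
\end{lemma}
\begin{proof}
Let $\theta=(\log q)^{-3}$.  Fix $0<n<q$ and put $g=\gcd(n,q)$.  As $p$
runs through $\ZZ/q$, the residue $np$ takes each multiple of~$g$ exactly
$g$ times.  At most $2\theta q/(ng)$ nonzero multiples of~$g$ have absolute
value less than $\theta q/n$.  So at most $2\theta q/n$ values of~$p$
satisfy $0<n\|np/q\|<\theta$.  Summing over~$n$ leaves at most
$2\theta q(1+\log q)$ exceptions.  If $q$ has $r$ distinct prime factors,
then at least $q/(r+1) \geq q/(1+\log_2q)$ residues are prime to~$q$.
\end{proof}

For explicit examples, call $T(p,q)$ a \textbf{Fibonacci tetrahedron} if
$p$ and $q$ are consecutive Fibonacci numbers.  If all partial quotients of
$p/q$ are at most~$b$, then $\delta(p,q) \geq 1/(b+2)$
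\cite[Chapter~5]{Nie}.  So Fibonacci tetrahedra have $\delta \geq 1/4$.

\begin{cor}\label{c:kappa}
\mbox{}
\begin{enumerate}
\item
If $T$ is a Fibonacci tetrahedron of volume
$q \geq (24c^4)^{6(3/2)^c}$, then none of $T,2T,\dots,cT$ has a regular
unimodular triangulation.
\item
As $q \to \infty$, all but a proportion $O(1/\log q)$ of the integers
$0<p<q$ prime to~$q$ satisfy
$$
  \kappa(T(p,q))\ \geq\ (1-o(1))\log_{3/2}\log q.
$$
\item
For every $d \geq 3$, the function $\kappa$ is unbounded on lattice
$d$-polytopes.
\end{enumerate}
\end{cor}
\begin{proof}
If $cT(p,q)$ has a regular unimodular triangulation, then
Theorem~\ref{t:main} gives
\begin{equation}\label{eq:uni}
  q^{(2/3)^c}\ <\ (6c^4/\delta)^6.
\end{equation}
This proves~(1), because the threshold there increases with~$c$.

For~(2), Lemma~\ref{l:generic} lets us assume that
$\delta \geq (\log q)^{-3}$.  We may also assume that
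$c=\kappa(T(p,q)) \leq \log q$.  Then~(\ref{eq:uni}) gives
$(2/3)^c\log q=O(\log\log q)$, as required.

For~(3), a regular unimodular triangulation restricts to one on each face.
Hence $\kappa(T\times[0,1]^{d-3}) \geq \kappa(T)$.
\end{proof}

Every lattice polygon has a regular unimodular triangulation, so the
restriction $d \geq 3$ is necessary.

We turn to semigroup rings.  Let $Q$ be the semigroup of lattice points in
the cone over~$T$.  For $c \geq 2$, the Veronese subring $k[Q]^{(c)}$ is
generated by the lattice points of~$cT$ \cite{BGT}.  Let $I_{cT}$ be its
toric ideal with respect to these generators.

\begin{cor}\label{c:veronese}
Given $C$ and~$\mu$, there is a normal semigroup ring $k[Q]$ of
dimension~$4$ with the following property.  For $2 \leq c \leq C$ and every
term order, the initial ideal of~$I_{cT}$ has a minimal prime of
multiplicity greater than~$\mu$.  In particular, for $\mu \geq 1$ none of
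these initial ideals is a Stanley--Reisner ideal.
\end{cor}
\begin{proof}
The minimal primes of a monomial initial ideal of~$I_{cT}$ correspond to
the tetrahedra of a regular triangulation of~$cT$, and their multiplicities
are the volumes of those tetrahedra \cite[Theorems~8.3 and~8.8]{Stu96}.
Apply Theorem~\ref{t:main} to a Fibonacci tetrahedron of large volume.
\end{proof}

\begin{remark}
These rings are otherwise well behaved.  They are Koszul for $c \geq 3$
\cite{BGT}.  Their cones are simplicial, so each $I_{cT}$ with $c \geq 2$
has a Cohen--Macaulay monomial initial ideal \cite{OT}.  For $c=4$ and
$c \geq 6$, the polytope $cT$ has a unimodular triangulation \cite{KS,SZ}.
Note also that all edges of~$cT$ have lattice length~$c$.  Thus long edges,
which guarantee normality \cite{Gub}, do not guarantee a regular unimodular
triangulation.
\end{remark}

The cone over $T\times\{1\} \subset \RR^4$ can also be regarded as a fan.
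It then defines an affine toric fourfold~$X_T$, which is Gorenstein and
terminal because $T$ is an empty lattice simplex.  Toric resolutions
of~$X_T$ are subdivisions of this cone into unimodular cones, and the
projective ones are the regular subdivisions.  A ray whose primitive
generator has last coordinate~$h$ gives a divisor of discrepancy $h-1$.

\begin{cor}\label{c:res}
For every integer $a \geq 1$, there is a Gorenstein terminal affine toric
fourfold all of whose projective toric resolutions contain a divisor of
discrepancy at least~$a$.
\end{cor}
\begin{proof}
Suppose that $X_T$ has a projective toric resolution in which all primitive
ray generators have last coordinate at most~$a$.  Put $c=a!$.  Intersecting
the fan with the hyperplane where the last coordinate is~$c$ gives a
regular triangulation of~$cT$ with lattice vertices.  A maximal cone whose
generators have last coordinates $h_1,\dots,h_4$ gives a tetrahedron of
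volume $c^3/(h_1h_2h_3h_4) \leq c^3$.  This contradicts
Theorem~\ref{t:main} when $T$ is a Fibonacci tetrahedron of large volume.
\end{proof}

\begin{remark}
Projectivity is essential here.  The cones over a unimodular triangulation
of~$4T$ have multiplicity at most~$4$, and their generators have last
coordinate at most~$4$.  Resolve them by stellar subdivisions at lattice
points of fundamental parallelepipeds.  Each subdivision of a cone lowers
its multiplicity, and multiplies the largest last coordinate by at
most~$4$.  So every $X_T$ has a toric resolution with all discrepancies
less than~$256$.
\end{remark}

\section{Remarks and further directions}\label{sec:further}

Regularity enters the proof through the convex functions~$\psi_z$.  They
supply the convex regions in Lemma~\ref{l:channel} and the monotonicity in
Lemma~\ref{l:scarce}.  Some such input is unavoidable, since by
Corollary~\ref{c:kappa} the triangulations of~$4T$ in \cite{KS} are
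nonregular for almost all~$T$.  For $d \geq 4$ it remains open whether a
uniform dilation factor exists when regularity is not required.  Our result
shows that a positive answer would have to use nonregular triangulations,
already on three-dimensional faces.

The true growth of~$\kappa$ on empty tetrahedra is unknown.  The double
logarithm comes from the exponent $2/3$ in Proposition~\ref{p:step}, which
is the price of crossing from the floor of a region to its ceiling.  Every
other step loses only a factor polynomial in $c$, $V$ and~$1/\delta$.  It
is natural to ask whether $\kappa(T(p,q))$ is governed by the length of the
continued fraction of~$p/q$.

Recent work on matroid polytopes \cite{BCLLM,DFMR} shows that regularity,
unimodularity and flagness can be incompatible for one specific polytope.
The obstruction found here needs no flagness and survives any bounded
dilation.  It does depend on the singularities of~$T$, because the top and
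bottom layers must be segments.  It therefore leaves open whether every
smooth polytope has a regular unimodular triangulation.

\end{document}
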